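\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Soliton resolution for the KP-I equation in the energy space}
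\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite-energy solution of the KP-I equation on the plane decomposes, as $t\to\pm\infty$, into a finite or countable sum of solitary waves and a remainder which tends to zero in $L^q$ for $2<q<6$. No smallness, decay, symmetry or spectral assumption is made. The velocities and masses are given by the zeros of a conserved holomorphic function. The proof rests on a bound for the minors of the spectral projections of the Lax pair which is uniform in their order. Applied to points far apart in space-time, this bound forces every local limit of the solution to be a solitary wave.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

We study the large-time dynamics of the Kadomtsev--Petviashvili I equation
\begin{equation}\label{KP}
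u_t+u_{xxx}+6uu_x-3\partial_x^{-1}u_{yy}=0,\qquad u(0,x,y)=u_0(x,y),
\end{equation}
a model for long waves with weak transverse dependence, such as water waves with strong surface tension. Its energy space $E$ consists of the real-valued functions of $X=(x,y)\in\R^2$ with
\[
\|u\|_E^2:=\|u\|_{L^2}^2+\|u_x\|_{L^2}^2+\|\partial_x^{-1}u_y\|_{L^2}^2<\infty .
\]
One has $E\subset H^{1/2}\cap L^6$ and $\|u\|_{L^3}^3\le C\|u\|_{L^2}^{3/2}\|u\|_E^{3/2}$, see \cite{dBS}. Ionescu, Kenig and Tataru \cite[Theorem 1.1]{IKT} proved that data with all their $x$-derivatives in $E$ have a unique global solution in the same class, and that the solution map extends continuously from $E$ to $C([-T,T],E)$ for every $T$. These are the solutions considered here. They conserve the mass $\|u\|_{L^2}^2$ and the energy, so they are bounded in $E$.

A \emph{solitary wave of velocity $c\in\R^2$} is a function $Q\in E$ such that $Q(X-ct)$ solves \eqref{KP}. The basic example is the lump \cite{MZBIM},
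\begin{equation}\label{lump}
Q_k=2\partial_x^2\log\Big(|x-2ky|^2+\frac1{4(\im k)^2}\Big),\qquad c(k)=\big(12|k|^2,\,12\re k\big),
\end{equation}
where $k$ lies in the upper half-plane $\C_+$. Its mass is $16\pi\im k$. There are also solitary waves with several humps \cite{PS}. Liu, Wei and Yang \cite{LWY} showed that all of them are rational, and that the lump is the only ground state up to translations. The soliton resolution conjecture predicts that a solution eventually splits into solitary waves and a part which disperses. We prove this for all data in the energy space.

\begin{theorem}\label{thm:main}
Let $u_0\in E$. There exist a finite (possibly empty) or countable family of distinct velocities $c_j$, positive integers $N_j$ and, for every $t$, solitary waves $Q_{j,1}^t,\dots,Q_{j,N_j}^t$ of velocity $c_j$, some of which may vanish, such that
\begin{equation}\label{resolution}
\lim_{J\to\infty}\ \limsup_{t\to\pm\infty}\Big\|u(t)-\sum_{j\le J}\sum_{i=1}^{N_j}Q_{j,i}^t(\cdot-c_jt)\Big\|_{L^q}=0,\qquad 2<q<6 .
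\end{equation}
For each $j$, the mass $\sum_i\|Q_{j,i}^t\|_{L^2}^2$ is positive and independent of $t$, and as $t\to\pm\infty$,
\begin{equation}\label{decouple}
\sum_{i\ne i'}\|Q_{j,i}^tQ_{j,i'}^t\|_{L^1}+\sum_i\big\|\min(1,|X|/|t|)\,Q_{j,i}^t\big\|_{L^2}\longrightarrow0 .
\end{equation}
\end{theorem}

Thus the waves decouple, and each stays within $o(t)$ of its ray. They must be allowed to depend on $t$, since there are rational solutions made of two lumps which separate like $|t|^{1/2}$ \cite{GPS,VA}. The remainder may carry positive mass, so $q=2$ is excluded. We prove that the remainder disperses, and we do not claim that it approaches a fixed solution of the linear equation. For KP-II, that stronger property is known to require some localization of the data \cite{Chen}. Section \ref{sec:precise} identifies $c_j$, $N_j$ and the masses, and Section \ref{sec:strategy} describes the proof.

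Our starting point is the work of Gassot, G\'erard and Miller \cite{GGM}, who proved soliton resolution for the Benjamin--Ono equation with decaying data; see \cite{GG,BKV,PT} for later developments. The KP-I equation is the two-dimensional counterpart of that problem. Both equations have rational solitons, and in both cases inverse scattering leads to a nonlocal Riemann--Hilbert problem, to which nonlinear steepest descent does not apply. From \cite{GGM} we take the plan of computing limits along rays directly from spectral data, and then accounting for the mass by a conserved quantity. Their main tool is an explicit formula specific to Benjamin--Ono, so the limits have to be found in a different way here.

Inverse scattering for KP-I goes back to Manakov \cite{Man} and Fokas and Ablowitz \cite{FA}, and was made rigorous for localized potentials by Zhou \cite{Zhou}. Decay and scattering for small localized data were obtained in \cite{HN,HIT}, and pointwise asymptotics in \cite{DLP}. These results exclude lumps. For large data, \cite{MMPP} proves decay along a sequence of times in certain regions of the plane. The lump is orbitally stable \cite{LW}, but we know of no earlier proof of its asymptotic stability under general finite-energy perturbations. That is a special case of our theorem, see Corollary \ref{cor}.

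Among non-integrable equations, soliton resolution for all bounded finite-energy solutions is known for the radial energy-critical wave equation \cite{DKM,JL}, and without symmetry along a sequence of times \cite{DJKM}. Like those works, and like the work of Martel and Merle \cite{MM} on generalized KdV equations, we reduce the problem to a rigidity theorem for limits of the solution. Our proof of rigidity uses no monotonicity formula.

\section{A more precise formulation of the main result}\label{sec:precise}

\subsection{The Lax pair and the determinant}
Set $D=-\ii\partial_x$ and $v=\partial_x^{-1}u_y$. The Lax pair of \eqref{KP} is
\begin{equation}\label{Lax}
\ii\psi_y+\psi_{xx}+u\psi=0,\qquad \psi_t+4\psi_{xxx}+6u\psi_x+3(u_x-\ii v)\psi=0 .
\end{equation}
Up to sign, the commutator of these two operators is the left side of \eqref{KP}. We write $p=(t,x,y)$ and
\[
\theta(p,k)=kx-k^2y+4k^3t,\qquad \kappa=|\im k| .
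\]
With $\psi=\ee^{\ii\theta}\mu$, the first equation becomes $(\cL_k+u)\mu=0$, where $\cL_k=\ii\partial_y+\partial_x^2+2\ii k\partial_x$. For $k\notin\R$, let $G_k=-\cL_k^{-1}$ be the Fourier multiplier with symbol $1/\sigma_k$, where $\sigma_k=\eta+\xi^2+2k\xi$. The Miura variable $w=\mu_x/\mu$ satisfies
\begin{equation}\label{Miura}
w=\partial_xG_k(u+w^2).
\end{equation}
For $u\in E$ and large $\kappa$, Appendix \ref{app:jost} constructs a solution $w=w[u]$ with $\|w\|_{L^2}=O(1/\kappa)$. We define
\begin{equation}\label{Delta}
d_u(k)=\int_{\R^2}w^2\dd X,\qquad \Delta_u(k)=\exp\Big(\frac{\ii}{2\pi}\int_k^{k+\ii\infty}d_u(l)\dd l\Big),
\end{equation}
so that $d_u=2\pi\ii\,\Delta_u'/\Delta_u$.

\begin{proposition}\label{prop:Delta}
For $u\in E$, the function $\Delta_u$ extends holomorphically to $\C_+$, with $|\Delta_u|\le1$. It depends continuously on $u$, locally uniformly in $k$, and it is conserved by \eqref{KP}.
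\end{proposition}

This is proved in Sections \ref{sec:static} and \ref{sec:kernel}. The function $\Delta_u$ is a perturbation determinant, in the spirit of \cite{KVZ}. For the Miura transformation of the KP equations see \cite{KM}.

\subsection{Solitary waves and zeros of the determinant}
Let $\Delta=\Delta_{u_0}$. Let $k_j$ be its distinct zeros in $\C_+$, let $N_j$ be their multiplicities, and put $c_j=c(k_j)$.

\begin{theorem}[Resolution and spectral data]\label{thm:precise}
Theorem \ref{thm:main} holds with these $c_j$ and $N_j$, and
\begin{equation}\label{mass}
\sum_i\|Q^t_{j,i}\|_{L^2}^2=16\pi N_j\im k_j .
\end{equation}
Moreover, every sequence $t_n$ with $|t_n|\to\infty$ has a subsequence along which
\begin{equation}\label{profiles}
u(t_n)=\sum_{i\le I}Q^i(\cdot-X_n^i)+r_n^I,\qquad \lim_{I\to\infty}\limsup_{n\to\infty}\|r_n^I\|_{L^q}=0\quad(2<q<6),
\end{equation}
with $|X^i_n-X^{i'}_n|\to\infty$ for $i\ne i'$. Each $Q^i$ is a solitary wave of velocity $c_{j(i)}=\lim X_n^i/t_n$. Its mass is $16\pi m_i\im k_{j(i)}$ for a positive integer $m_i$, and $\sum_{j(i)=j}m_i=N_j$ for every $j$.
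\end{theorem}

\begin{corollary}\label{cor}
Let $u_0\in E$ and $2<q<6$.
\begin{enumerate}
\item $\|u(t)\|_{L^q}\to0$ if and only if $\Delta$ has no zero in $\C_+$.
\item If $N_j=1$, then $Q^t_{j,1}=Q_{k_j}(\cdot-X_j(t))$ with $X_j(t)=o(t)$.
\item Given $k\in\C_+$ and $\epsilon>0$, there are $\delta>0$ and a disc $B$ centred at $c(k)$ with the following property. If $\|u_0-Q_k\|_E<\delta$, there exist $k_1$ and $X(t)=c(k_1)t+o(t)$, with $|k_1-k|<\epsilon$ and $c(k_1)\in B$, such that $r(t)=u(t)-Q_{k_1}(\cdot-X(t))$ satisfies
\[
\lim_{t\to\pm\infty}\|r(t)\|_{L^q(tB)}=0,\qquad \limsup_{t\to\pm\infty}\|r(t)\|_{L^2}<\epsilon .
\]
\item If $u(T)$ is a translate of $u_0$ for some $T\ne0$, then $u_0$ is a solitary wave. In particular there are no finite-energy breathers.
\end{enumerate}
\end{corollary}

Statement (1) is immediate. For (2), a Galilean transformation reduces to $\re k_j=0$. At a given velocity, the Pohozaev identities \cite{dBS} make the action of a solitary wave proportional to its mass. A solitary wave with the velocity and mass of the lump is therefore a ground state, hence a translate of the lump by \cite{LWY}. For (3), formula \eqref{DeltaQ} below shows that $\Delta_{Q_k}$ has a simple zero at $k$. By Hurwitz's theorem, $\Delta$ has exactly one zero $k_1$ near $k$. Then (2) applies, and $\|r(t)\|_{L^2}^2\to\|u_0\|_{L^2}^2-16\pi\im k_1$. For (4), take $t_n=nT$ in \eqref{profiles}.

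\section{Strategy of proof}\label{sec:strategy}

Fix a closed ball $\cB\subset E$, centred at $0$, which contains the orbits of all data within distance $1$ of $u_0$. Constants may depend on $\cB$. Let $\Omega$ be the set of weakly continuous maps $\R\to\cB$ which solve \eqref{KP} in the sense of distributions. We give it the topology of weak convergence in $E$, locally uniformly in time. The time derivatives are bounded in $H^{-2}$, so $\Omega$ is compact and metrizable. It is invariant under translations in $p$.

\subsection{The two-point function}
Without decay, the function $\mu$ cannot be normalized at infinity. Its product with a solution of the transposed equation still makes sense. The next lemma is proved in Appendix \ref{app:jost}.

\begin{lemma}\label{lem:jost}
There is $R\ge2$ such that the following holds for $\im k\ge R$, all objects being holomorphic in $k$.
\begin{enumerate}
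\item For $u\in\cB$, equation \eqref{Miura} has a solution $w[u]$ with $\|w\|_{L^2}\le C/\kappa$, and $kw\to\ii u/2$ in $L^2$ as $k\to\ii\infty$. For fixed $k$, the map $u\mapsto w[u]$ commutes with translations, vanishes at $0$, is bounded and weakly continuous into $E+\ii E$, and is norm continuous into $L^2$.
\item For $u\in\Omega$ there is a function $\Phi^u(p,p',k)$, jointly continuous in $(u,p,p')$ and covariant under translations, such that $\Phi^0=1$ and
\begin{gather}
\Phi(p_1,p_2)\Phi(p_3,p_4)=\Phi(p_1,p_4)\Phi(p_3,p_2),\qquad \partial_x\Phi(p,p')=w(p)\Phi(p,p'),\label{rankone}\\
|\log\Phi(p,p',k)|\le C\kappa^{-1/4}\log^{1/2}\big(|k|+|p-p'|\big).\label{logPhi}
\end{gather}
For $t=t'$, it is given by a weakly continuous function of $u(t)$ defined on all of $\cB$.
\item If $u$ takes values in $\partial_xH^\infty$, then $\Phi=\mu(p,k)\mu^\dagger(p',k)$. Here $\mu$ is the unique solution of $(\cL_k+u)\mu=0$ with $\mu-1\in L^4+L^6$, and $\mu^\dagger(k)=\overline{\mu(\bar k)}$.
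\end{enumerate}
\end{lemma}

We increase $R$ so that $|\Delta_u|\ge1/2$ for $\im k\ge R$ and $u\in\cB$, and we set
\[
\Psi(p,p',k)=\ee^{\ii\theta(p-p',k)}\Phi(p,p',k).
\]
A \emph{line} is a subset of $\R^3$ on which $t$ and $y$ are fixed. An \emph{elementary test function} is a compactly supported $L^2$ function on a line, and a \emph{test function} is a finite sum of these. We write
\[
\Phi_k(g,g')=\iint\overline{g(p)}\,\Phi(p,p',k)\,g'(p')\dd x\dd x',
\]
and we define $\Psi_k(g,g')$ in the same way. The following theorem is our main tool.

\begin{theorem}[Bound on minors]\label{thm:minors}
Let $u$ be the solution with datum $u_0\in E$. The space of test functions carries a Hilbert seminorm $\|\cdot\|$, equal to the $L^2$ norm on each line, and sesquilinear forms $\Pi_k$, meromorphic in $k\in\C_+$, with the following properties.
\begin{enumerate}
\item $\Psi_k=-2\pi\,\partial_k\Pi_k$ for $\im k\ge R$. This extends $\Psi_k$ and $\Phi_k$ meromorphically to $\C_+$.
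\item For all $r$ and all test functions $g_1,g_1',\dots,g_r,g_r'$, the function $\Delta(k)\det[\Pi_k(g_i,g_j')]$ is holomorphic, and bounded on bounded subsets of $\C_+$. For almost all real $\lambda,\lambda'$, the boundary values satisfy $|\Delta(\lambda)\Pi_\lambda(g_1,g_1')|\le\|g_1\|\|g_1'\|$ and
\begin{equation}\label{minors}
\big|\Delta(\lambda)\Delta(\lambda')\det\big[(\Pi_\lambda-\Pi_{\lambda'})(g_i,g_j')\big]\big|\le\prod_{i=1}^r\|g_i\|\|g_i'\| .
\end{equation}
\item If $g,g'$ are elementary, of norm one, and supported in a common set of diameter at most $T\ge1$, then for $k\in\C_+$,
\begin{equation}\label{growth}
|\Delta(k)\Pi_k(g,g')|\le\ee^{CT\kappa\la k\ra^2},\qquad |\Delta(k)^2\Phi_k(g,g')|\le CT\la k\ra^3/\kappa .
\end{equation}
\end{enumerate}
\end{theorem}

In the course of its proof we shall also see that $u$, and every limit in $\Omega$ of translates of $u$, satisfies in the sense of distributions
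\begin{equation}\label{law}
\big(\partial_t-12k^2\partial_x-6\ii\partial_x\partial_y-2\partial_x^3\big)w^2=2\cL_kJ+3\partial_x(u^2),\qquad J=3uw+2w^3+6\ii kw^2 .
\end{equation}

\subsection{Reduction to a rigidity theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Suppose that $|p_n|\to\infty$, that $p_n/|p_n|\to e$, and that $u(p_n+\cdot)\to U\ne0$ in $\Omega$. Then there is $j$ such that $e$ is proportional to $(1,c_j)$ and $U(t,X)=U(0,X-c_jt)$.
\end{theorem}

\begin{lemma}
Theorem \ref{thm:rigid} implies Theorems \ref{thm:main} and \ref{thm:precise}.
\end{lemma}

\begin{proof}
{\bf First step. The profiles.} By Lions' lemma in $H^{1/2}$ and interpolation, a bounded sequence in $E$ all of whose translates tend weakly to zero tends to zero in $L^q$ for $2<q<6$. The usual extraction of profiles \cite{Ger} therefore gives \eqref{profiles}, where $Q^i\ne0$ is the weak limit of $u(t_n,X_n^i+\cdot)$, the series $\sum\|Q^i\|_E^2$ is bounded in terms of $\cB$, and $\limsup_n\|r_n^I\|_{L^2}\le\|u_0\|_{L^2}$. After a further extraction, Theorem \ref{thm:rigid} applies to $p_n=(t_n,X^i_n)$. So $Q=Q^i$ is a solitary wave of some velocity $c_j=(c',c'')$, and $X_n^i/t_n\to c_j$.

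For this wave, $\partial_t=-c_j\cdot\nabla$ in \eqref{law}. Test \eqref{law} against $x\chi(X/\rho)$ and $y\chi(X/\rho)$, where $\chi$ is a cutoff, and let $\rho\to\infty$. Since $w^2$, $J$ and $Q^2$ are integrable,
\[
-(c'+12k^2)d_Q=4\ii k\int J+3\|Q\|_{L^2}^2,\qquad -c''d_Q=2\ii\int J .
\]
Now $c'-2kc''+12k^2=12(k-k_j)(k-\bar k_j)$, so
\begin{equation}\label{DeltaQ}
d_Q=-\frac{\|Q\|_{L^2}^2}{4(k-k_j)(k-\bar k_j)},\qquad \Delta_Q=\Big(\frac{k-k_j}{k-\bar k_j}\Big)^{m},\qquad m=\frac{\|Q\|_{L^2}^2}{16\pi\im k_j}.
\end{equation}
As $\Delta_Q$ is holomorphic in $\C_+$, the number $m$ is a positive integer.

{\bf Second step. Counting the zeros.} Fix $k$ with $\im k\ge R$. By weak continuity, the profiles of $w_n=w[u(t_n)]$ are the functions $w[Q^i]$, with the same centres. Hence
\[
s_n^I=w_n-\sum_{i\le I}w[Q^i](\cdot-X^i_n)
\]
tends to zero in $L^4$ when $n\to\infty$ and then $I\to\infty$. By \eqref{Miura}, $s_n^I-\partial_xG_kr_n^I$ tends to zero in $L^2$ in the same sense. Expanding $\int w_n^2=d_{u_0}$ gives
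\[
\lim_{I\to\infty}\limsup_{n\to\infty}\Big|d_{u_0}(k)-\sum_{i\le I}d_{Q^i}(k)-\int(\partial_xG_kr_n^I)^2\Big|=0 .
\]
The last integral is holomorphic in all of $\C_+$, and is bounded by $\|r_n^I\|_{L^2}^2/4\kappa^2$. By Montel's theorem, $d_{u_0}-\sum_id_{Q^i}$ is holomorphic in $\C_+$. Comparing residues at $k_j$ gives $\sum_{j(i)=j}m_i=N_j$. In particular $16\pi\sum_j N_j\im k_j\le\|u_0\|_{L^2}^2$.

{\bf Third step. Continuous time.} Fix $j$, and a closed disc $B_j$ centred at $c_j$ which contains no other $c_{j'}$. Consider the $N_j$-tuples $(Q_i)$ of solitary waves in $\cB$ with velocity $c_j$ and total mass \eqref{mass}. To such a tuple assign the left side of \eqref{decouple} plus
\[
\Big\|\one_{tB_j}u(t)-\sum_iQ_i(\cdot-c_jt)\Big\|_{L^3}.
\]
By the first two steps, every sequence $|t_n|\to\infty$ has a subsequence along which the infimum of this quantity tends to zero. So the infimum tends to zero as $t\to\pm\infty$. Let $(Q^t_{j,i})_i$ attain it up to $\la t\ra^{-1}$.

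Along any sequence as in \eqref{profiles}, the cube of the $L^3$ norm in \eqref{resolution} then tends to
\[
\sum_{j(i)>J}\|Q^i\|_{L^3}^3\le C\sup_{j(i)>J}\|Q^i\|_{L^2}\sum_i\|Q^i\|_E^2\le C\Big(\sum_{j>J}N_j\im k_j\Big)^{1/2}.
\]
This proves \eqref{resolution} for $q=3$. For other $q$, interpolation first shows that $\sum_iQ^{t_n}_{j,i}(\cdot-c_jt_n)$ differs from the sum of the profiles of velocity $c_j$ by $o(1)$ in $L^q$. Subtracting finitely many profiles from $u(t_n)$ does not increase its limiting $E$ norm, so a second interpolation gives \eqref{resolution}.
\end{proof}

\subsection{How rigidity is proved}
By Theorem \ref{thm:minors}, no minor of $\Pi$ is more singular than $1/\Delta$, whatever its order. We add to a given minor one row and one column, located near $p_n$. As $n\to\infty$ the new entries decouple, and the minor is multiplied by a matrix element belonging to $U$. If that matrix element had a singularity, repeating the operation would produce arbitrarily singular minors. Section \ref{sec:rational} makes this precise and shows that $\Phi^U$ is rational in $k$. This is analogous to Remling's theorem that right limits of Jacobi matrices are reflectionless on the absolutely continuous spectrum \cite{Rem}. Section \ref{sec:soliton} then shows that $U$ is a solitary wave.

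\section{Spectral projections at fixed time}\label{sec:static}

For $k\in\overline{\C_+}$, we regard $G_k$ as an integral operator in $y$ whose kernel is the contraction of $L^2(\R_x)$
\begin{equation}\label{Gkernel}
G_k(y,y')=\ii\,\ee^{-\ii(y-y')(D^2+2kD)}\big(\one_{y>y'}-\one_{D>0}\big).
\end{equation}
Its scalar convolution kernel is
\begin{equation}\label{gk}
g_k(x,y)=\frac{\ii\operatorname{sgn}y}{2\pi}\int_{\xi y<0}\ee^{\ii(z_k\xi-y\xi^2)}\dd\xi,\qquad z_k=x-2ky .
\end{equation}
On the integrand, $\partial_k+\ii z_k$ acts as $\partial_\xi$. Therefore
\begin{equation}\label{dG}
\partial_kG_k+\ii[z_k,G_k]=\frac{\ii}{2\pi}\,1\otimes1 .
\end{equation}
The symbol of \eqref{Gkernel} has $L^2$ norm $C(\kappa|y-y'|)^{-1/2}$. The Hausdorff--Young and Hardy--Littlewood--Sobolev inequalities give
\begin{equation}\label{HLS}
\|G_k\|_{L^{4/3}\to L^4}+\|G_k\|_{L^{3/2}\to L^6}\le C\kappa^{-1/2},
\end{equation}
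and the same holds in the lower half-plane. By a $TT^*$ argument they also show that $G_k(\cdot,y')$ maps $L^2(\R)$ to $L^4(\R^2)$, and that $f\mapsto(G_kf)(y)$ maps $L^{4/3}(\R^2)$ to $L^2(\R)$. So for $u\in\cB$ and $\im k\ge R$, with $R$ large, the Green operator
\[
\cG_k=(1-G_ku)^{-1}G_k
\]
is given by a Neumann series in $L^4$. Its kernel $\cG_k(y,y')$ is a bounded operator on $L^2(\R)$, norm continuous with respect to $u\in L^2$. For a fixed $y$, put
\[
\sP_k=\ii\,\ee^{\ii kx}\cG_k(y,y)\ee^{-\ii kx},
\]
as a form on compactly supported functions. Let $\cD=\partial_xC_c^\infty(\R^2,\R)$, which is dense in $E$. We denote Schatten classes by $\fS_q$ and exterior powers by $\Lambda^r$, and we refer to \cite{Sim} for regularized determinants.

\begin{proposition}\label{prop:static}
Let $u\in\cB$.
\begin{enumerate}
\item $\Delta_u$ and $\Delta_u(k)\cG_k(y,y')$ extend holomorphically to $\C_+$, with norm at most $1$.
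\item For $t=t'$ and $\im k\ge R$, the kernel of $\partial_k(\ee^{\ii\theta}\cG_k\ee^{-\ii\theta})$ is $\frac{\ii}{2\pi}\Psi$. In particular $\Psi_k=-2\pi\,\partial_k\sP_k$ on each line.
\item The boundary values $\sP_\lambda$ are bounded projections, and $\sP_\lambda\sP_{\lambda'}=\sP_{\max(\lambda,\lambda')}$, for almost all $\lambda,\lambda'$.
\item If $u\in\cD$, then $\|\Lambda^r\sP_\lambda\|$ and $\|\Lambda^r(1-\sP_\lambda)\|$ are at most $|\Delta_u(\lambda)|^{-1}$, for every $r$.
\end{enumerate}
\end{proposition}

The identity in (2) is familiar from the resolvent approach of \cite{BPPP}. The projections $\sP_\lambda$ correspond to Zhou's triangular factorization of the scattering operator \cite{Zhou}.

\begin{proof}
Let first $u\in\cD$ be supported in a disc $B$, and let $K_k=G_ku$ act on $L^2(B)$.

{\bf First step. Schatten bounds.} Define $\Gamma:L^2(\R)\to L^2(B)$ by $\Gamma f=\ee^{-\ii yD^2}f$. The Strichartz inequality of \cite[Theorem 2]{FLLS} states that
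\[
\Big\|\int\ee^{\ii yD^2}V(\cdot,y)\ee^{-\ii yD^2}\dd y\Big\|_{\fS_3}\le C\|V\|_{L^{3/2}(\R^2)}.
\]
Hence $\Gamma\in\fS_6$. Let $K^{\rm r}$ be the part $y>y'$ of $\ii\Gamma\Gamma^*u$, and let $K^{\rm a}$ be the part $y<y'$ of $-\ii\Gamma\Gamma^*u$. These Volterra operators are quasinilpotent. They lie in $\fS_3$, because triangular truncation is bounded on $\fS_3$ \cite{GK}. For real $\lambda$, put $P=\one_{D>\lambda}$ and $P^\perp=1-P$. Conjugation by $\ee^{\ii(\lambda x-\lambda^2y)}$ turns $G_\lambda u$ and $G_\lambda^*u$ into
\[
K_+=K^{\rm r}-\ii\Gamma P\Gamma^*u,\qquad K_-=K^{\rm a}+\ii\Gamma P\Gamma^*u .
\]
By \eqref{Gkernel}, $K_k$ is the Poisson integral of $K_\lambda$. So $K_k$ is bounded in $\fS_3$ on $\overline{\C_+}$. Integrating \eqref{dG} shows that $K_k$ extends to an entire $\fS_3$-valued function. Finally $1/\sigma_{\ii\kappa}\to0$ in $L^1+L^3$ as $\kappa\to\infty$, so $K_{\ii\kappa}\to0$ in $\fS_3$ by the Kato--Seiler--Simon inequality.

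{\bf Second step. Identification of $\Delta_u$.} For large $\im k$, let $m=\mu-1=\cG_ku\in L^4$. Then $\cL_k(m-\log\mu)=w^2-um$, and $m-\log\mu=O(m^2)\in L^2$. Testing against $\chi(X/\rho)$ and letting $\rho\to\infty$ gives
\begin{equation}\label{dum}
d_u=\int um .
\end{equation}
Use \eqref{dG} in $\partial_k\log\det_3(1-K_k)=-\tr\big((1-K_k)^{-1}K_k^2\,\partial_kK_k\big)$. The commutator has no trace, and we obtain
\[
\partial_k\log{\det}_3(1-K_k)=-\frac{\ii}{2\pi}\Big(d_u-\int uG_ku\Big).
\]
On the Fourier side, $\Gamma^*u\Gamma$ has kernel $\frac1{2\pi}\hat u(l-l',l'^2-l^2)$. It is Hilbert--Schmidt because $\hat u(0,\eta)=0$. So $M(\lambda)=\|P^\perp\Gamma^*u\Gamma P\|_{\fS_2}^2$ is bounded and continuous. Symmetrizing $1/\sigma_k$ and substituting $\xi=l-l'$, $\eta=l'^2-l^2$, we see that $M\in L^1$ and
\[
\int uG_ku=-\frac1{4\pi^2}\int\frac{|\hat u|^2\dd\xi\dd\eta}{(2k+\eta/\xi)^2-\xi^2}=-\int\frac{M(\lambda)}{(\lambda-k)^2}\dd\lambda .
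\]
It follows that
\begin{equation}\label{det3}
\Delta_u(k)={\det}_3(1-K_k)\,\exp\Big(\frac{\ii}{2\pi}\int\frac{M(\lambda)}{\lambda-k}\dd\lambda\Big).
\end{equation}
The modulus of the exponential lies between $\ee^{-\sup M/2}$ and $1$, and its boundary value is $\ee^{-M/2}$. Thus $\Delta_u$ is bounded and holomorphic in $\C_+$. So is $\Delta_u\cG_k(y,y')$, since $\det_3(1-K)(1-K)^{-1}$ is bounded on bounded subsets of $\fS_3$.

{\bf Third step. The real axis.} The scattering operator of $\ii\psi_y+\psi_{xx}+su\psi=0$ and its inverse are
\[
S=1+\ii s\Gamma^*u(1-sK^{\rm r})^{-1}\Gamma,\qquad S^{-1}=1-\ii s\Gamma^*u(1-sK^{\rm a})^{-1}\Gamma .
\]
They are entire in $s$, unitary for real $s$, and differ from $1$ by Hilbert--Schmidt operators. We claim that, on the range of $P$,
\begin{equation}\label{detS}
\det(PS^{-1}PSP)=\ee^{-s^2M(\lambda)}\,{\det}_3(1-sK_+)\,{\det}_3(1-sK_-).
\end{equation}
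Since $PS^{-1}PSP=P-PS^{-1}P^\perp SP$, the left side is entire, and its logarithm is $-s^2M+O(s^3)$. It remains to compare the terms of order at least three in the logarithms.

For a formal series $A=1+\sum s^nA_n$ with $A_n\in\fS_{\max(3/n,1)}$, let $\tau(A)$ be the trace of the terms of order $n\ge3$ in $\log A$. By the Campbell--Hausdorff formula and cyclicity of the trace, $\tau$ is additive on products. It vanishes on $1-sK^{\rm r}$. Hence
\[
\tau(1-sK_+)=\tau\big(1+\ii s(1-sK^{\rm r})^{-1}\Gamma P\Gamma^*u\big)=\tau(PSP).
\]
In the same way $\tau(1-sK_-)=\tau(PS^{-1}P)$. This proves \eqref{detS}. At $s=1$ it reads
\[
|\Delta_u(\lambda)|^2=\det(PS^*PSP)\le1 .
\]

Let $\lambda$ avoid the discrete set where this vanishes, so that $PSP$ is invertible. By \eqref{Gkernel}, the function $y\mapsto\ee^{\ii\theta}\cG_\lambda(y,y')\ee^{-\ii\theta}g$ solves the Schr\"odinger equation for $y\ne y'$ and jumps by $\ii g$ at $y'$. Its incoming state is in the range of $P$, and its outgoing state is in the range of $P^\perp$. It therefore equals $\ii\,\mathcal U(y,y')(\one_{y>y'}-\sP_\lambda)g$, where $\mathcal U$ is the unitary propagator and $\sP_\lambda$ is taken at $y'$. Identify solutions with their incoming states. Then $\sP_\lambda$ is the projection onto $\operatorname{Ran}P$ along $S^{-1}\operatorname{Ran}P^\perp$, so
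\[
\sP_\lambda=(PSP)^{-1}PS,\qquad \sP_\lambda\sP_\lambda^*=(PS^*PSP)^{-1}P .
\]
The nonzero singular values of $\sP_\lambda$ are thus at least $1$, and their product is $|\Delta_u(\lambda)|^{-1}$. A projection and its complement have the same singular values greater than $1$. This proves (4). Then (1) follows from the maximum principle. The ranges of $\sP_\lambda$ decrease with $\lambda$ and the kernels increase, which gives (3). The derivation $\partial_k+\ii[z_k,\cdot\,]$ annihilates $u$, so by \eqref{dG} it sends $\cG_k$ to $\frac{\ii}{2\pi}\mu\otimes\mu^\dagger$. This is (2).

{\bf Fourth step. General potentials.} Approximate $u\in\cB$ in $E$ by elements of $\cB\cap\cD$. For $\im k\ge R$, the objects $\Delta_u$, $\cG_k(y,y')$ and $\Phi$ converge. This gives (2), and (1) by Vitali's theorem. Put $C_k=\ii\cG_k(y,y)$, and $C_k^a=\ee^{\ii ax}C_{k+a}\ee^{-\ii ax}$ for $a\ge0$. For potentials in $\cD$, the identities $C_kC_k^a=C_k^aC_k=C_k^a$ hold on $\R$, hence in $\C_+$, where they pass to the limit. A bounded holomorphic operator function has strong nontangential limits almost everywhere, and (3) follows.
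\end{proof}

\section{Proof of Theorem \ref{thm:minors}}\label{sec:kernel}

Call $u_0\in\cD$ \emph{generic} if $\Delta_{u_0}$ has finitely many zeros in $\C_+$, all simple, and $1/\Delta_{u_0}$ is bounded outside any neighbourhood of them. Generic data are dense in $E$ by Lemma \ref{lem:generic}. We first prove the theorem for generic data whose orbit lies in $\cB$, with constants in \eqref{growth} depending only on $\cB$.

\subsection{Time evolution}
For $u_0\in\cD$, the functions $u$ and $\partial_x^{-1}u$ belong to $C(\R,H^\infty)$. Indeed, this holds locally in time \cite{IN}, and \cite{IKT} bounds $u$ and $u_y$ in every $L^2_yH^s_x$ on bounded time intervals. For $n\ge2$, the function $\partial_y^nu$ solves the linearized equation, with source terms $\partial_x(\partial_y^au\,\partial_y^{n-a}u)$, $0<a<n$. By interpolation and induction on $n$, these are $O(1+\|\partial_y^nu\|_{L^2_yH^s_x})$ in $L^2_yH^s_x$. The energy estimate then bounds $\partial_y^nu$, and Duhamel's formula controls $\partial_x^{-1}u$. Moreover $\frac{\mathrm d}{\mathrm dt}\int\rho(y)u^2=-6\int\rho'uv$. Truncating the weight $y^2$, we see that $yu(t)$ is locally bounded in $L^2$. So $u(t)$ is locally bounded in $L^1_yL^2_x$.

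Let $|\im k|\ge R$. Since $G_k\partial_x$ and $G_k\partial_y$ preserve $H^\infty$, the function $m=(1-G_ku)^{-1}G_ku$ and its space derivatives are $C^1$ in time with values in $L^4$. Apply the second operator in \eqref{Lax} to $\psi=\ee^{\ii\theta}(1+m)$, and multiply by $\ee^{-\ii\theta}$. The result lies in $L^4$ and is annihilated by $\cL_k+u$, so it vanishes. Thus $\psi$ solves both equations \eqref{Lax}. So does $\overline{\psi^\dagger}$, where $\psi^\dagger=\ee^{-\ii\theta}\mu^\dagger$.

With $W=w+\ii k$, these equations give
\[
\ii w_y+w_{xx}+2Ww_x+u_x=0,\qquad w_t=-\partial_x\big(4w_{xx}+12Ww_x+4W^3+6uW+3u_x-3\ii v\big).
\]
Multiply the second identity by $2w$, use the first to eliminate $u_x$ from the terms which are not derivatives, and use $v_x=u_y$. The result is \eqref{law}. Integrating it shows that $d_u$ and $\Delta_u$ are conserved. By density and Lemma \ref{lem:jost}(1), both facts extend to all $u_0\in E$, and \eqref{law} passes to limits in $\Omega$. Together with Proposition \ref{prop:static}(1) and Vitali's theorem, this proves Proposition \ref{prop:Delta}.

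\subsection{Construction of $\Pi$}
We have $m(y)=\int\cG_k(y,y')u(y')\dd y'$, and the transposed formula for $m^\dagger=\mu^\dagger-1$. By Proposition \ref{prop:static}(1), $\Delta m$ and $\Delta m^\dagger$ extend holomorphically to $\C_+$. Their $L^2$ norms on any line are at most $\|u(t)\|_{L^1_yL^2_x}$. The equations \eqref{Lax} persist by analytic continuation. The proof of \eqref{dum} applies to $u(t)$, and gives $d_u=\int um=\int um^\dagger$.

Near a zero $k_0$ of $\Delta$, write $\psi=\psi_{-1}/(k-k_0)+\psi_0+\cdots$, and similarly for $\psi^\dagger$. Since $d_u$ has a pole at $k_0$, neither $\psi_{-1}(t)$ nor $\psi^\dagger_{-1}(t)$ vanishes identically, for any $t$. By Proposition \ref{prop:static}(2), the residue
\[
\Res_{k_0}\Psi=\psi_{-1}(p)\psi_0^\dagger(p')+\psi_0(p)\psi^\dagger_{-1}(p')
\]
vanishes when $t=t'$. Hence $\psi_0=\gamma(t)\psi_{-1}$ and $\psi_0^\dagger=-\gamma(t)\psi_{-1}^\dagger$. Both $\psi_0$ and $\psi_{-1}$ solve \eqref{Lax}, so $\gamma$ is constant, and the residue vanishes for all $p,p'$. Therefore $-\Psi/2\pi$ has a meromorphic primitive $\Pi$, whose poles are simple with residues of rank one. It follows that $\Delta$ times any minor of $\Pi$ is holomorphic. Also $\Psi$ is locally bounded up to $\R$, so $\Pi$ is continuous up to $\R$.

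We now fix the constant of integration. The equations \eqref{Lax} are compatible, and their generators are skew-adjoint with smooth coefficients. They therefore define unitary propagators between the $L^2$ spaces of any two lines. Let $\iota g$ be the result of transporting each piece of $g$ to the line $t=y=0$ and adding, and set $\|g\|=\|\iota g\|_{L^2}$.

If $\chi$ is bounded with compact support, then $\int\chi\psi\dd\lambda$ and $\int\chi\overline{\psi^\dagger}\dd\lambda$ are weak solutions of \eqref{Lax}, locally bounded with values in $L^2_x$. By duality, they are transported by the propagators. On the line $t=y=0$ we have $\frac1{2\pi}\int_\lambda^{\lambda'}\psi\otimes\psi^\dagger=\sP_\lambda-\sP_{\lambda'}$. So the constant can be chosen in such a way that
\[
\Pi_\lambda(g,g')=\la\sP_\lambda\iota g',\iota g\ra,\qquad\lambda\in\R,
\]
for all test functions. By Proposition \ref{prop:static}(4),
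\begin{equation}\label{oneminor}
\big|\Delta(\lambda)\det[\Pi_\lambda(g_i,g_j')]\big|\le\prod\|g_i\|\|g_i'\|.
\end{equation}
The same proposition gives \eqref{minors}, because $\sP_\lambda-\sP_{\lambda'}=\sP_\lambda(1-\sP_{\lambda'})$ for $\lambda<\lambda'$.

\subsection{Uniform bounds}
Let $g,g',T$ be as in (3), and put $A=|\Pi_{\ii R}(g,g')|$. By \eqref{logPhi} and integration,
\[
|\Pi_k(g,g')|\le A+\ee^{CT\kappa\la k\ra^2}\qquad\text{for }\kappa\ge R .
\]
In the strip $0<\kappa<2R$, genericity gives a qualitative bound $\Delta\Pi=O(\ee^{C'|k|^2})$. The harmonic function $H=\im(k^3+5R^2k)$ is comparable to $\kappa\la k\ra^2$ there. By \eqref{oneminor} and the Phragm\'en--Lindel\"of principle,
\[
\log|\Delta(k)\Pi_k(g,g')|\le\frac{\kappa}{2R}\log(1+A)+CTH(k).
\]
At $k=\ii R$ this gives $A\le\ee^{CT}$, and the first bound in \eqref{growth} follows. The same argument bounds $\Delta$ times any fixed minor on bounded sets, uniformly in $u_0$.

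Where $T\kappa\la k\ra^2\le1$, apply Cauchy's estimates to $\Delta^2\partial_k\Pi=\Delta\,\partial_k(\Delta\Pi)-\Delta'\Delta\Pi$. They give $|\Delta^2\Psi_k|\le C/\kappa$. The factor $\ee^{\ii\theta(p-p',k)}$ and its inverse are bounded there, so also $|\Delta^2\Phi_k|\le C/\kappa$. In the rest of $\C_+$, the function $\Delta^2\Phi_k(g,g')/(k+\ii)^2$ is bounded and holomorphic, and it is $O(T)$ on the boundary. This proves the second bound in \eqref{growth}.

\subsection{Passage to the limit}
Let generic data $u_0^n$ converge to $u_0$ in $E$. Then $u^n\to u$ in $\Omega$, $\Delta_n\to\Delta$, and $\Phi^{u^n}\to\Phi^u$ for $\im k\ge R$. Along a free ultrafilter, take the limits of the seminorms and of the normal families $\Delta_n\Pi^n(g,g')$. This defines $\|\cdot\|$ and $\Delta\Pi$. Statements (1) and (3), and the first sentence of (2), pass to the limit.

Holomorphic functions which converge in $\C_+$, and are uniformly bounded on bounded sets, have boundary values which converge weakly-$*$ on bounded intervals. By Laplace's expansion, the function inside the modulus in \eqref{minors} is a finite sum of products of such a boundary value in $\lambda$ and one in $\lambda'$. So the boundary inequalities pass to the limit too. \qed

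\section{Rationality of the limit}\label{sec:rational}

We now assume the hypotheses of Theorem \ref{thm:rigid}. Write $T=|p_n|$ and
\[
h_n(k)=\theta(p_n,k)/T\longrightarrow h(k)=\theta(e,k).
\]
These are real polynomials, and $h'=e_x-2e_yk+12e_tk^2$ is not identically zero. All estimates in Sections \ref{sec:wronskian} and \ref{sec:real} hold on bounded subsets of $\C_+$, uniformly in $n$.

Let $f,f'$ be elementary test functions of norm one, and let $f_n,f_n'$ be their translates by $p_n$. By Lemma \ref{lem:jost}(2), \eqref{growth} and Vitali's theorem, $\Psi^U(f,f')$ extends meromorphically to $\C_+$, and
\[
\Delta^2\Psi(f_n,f_n')\longrightarrow\Delta^2\Psi^U(f,f')
\]
locally uniformly. The second bound in \eqref{growth} holds for $\Phi^U$ as well. For fixed test functions $g,g'$, write
\begin{equation}\label{alphabeta}
\Delta^2\Psi(f_n,g')=\ee^{\ii Th_n}\alpha_n,\qquad \Delta^2\Psi(g,f_n')=\ee^{-\ii Th_n}\beta_n .
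\end{equation}

\begin{lemma}\label{lem:product}
We have $|\alpha_n|+|\beta_n|\le CT/\kappa$, and for all $a,b\ge0$,
\[
|\alpha_n^{(a)}\beta_n^{(b)}|\le C_{a,b}\,T^{(a+b)/2}\kappa^{-a-b-10}.
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{growth}. By \eqref{rankone}, $\alpha_n\beta_n=\Delta^4\Psi(f_n,f_n')\Psi(g,g')=O(\kappa^{-2})$. If $\kappa\le T^{-1/4}$, the second bound follows from Cauchy's estimates. Otherwise, let $B$ be the disc of radius $T^{-1/2}$ about $k$. On $B$, the functions $\alpha_n,\beta_n$ are $O(T^2)$, and they differ from their Taylor polynomials of degree $16$ by $O(T^{-2})$. For polynomials of bounded degree, $\sup_B|P_1|\sup_B|P_2|\le C\sup_B|P_1P_2|$ by scaling and compactness. Hence $\sup_B|\alpha_n|\sup_B|\beta_n|\le C\kappa^{-2}$. Cauchy's estimates on $B$ finish the proof.
\end{proof}

\subsection{Wronskians}\label{sec:wronskian}
We measure the singularity of a function $H$ at a point $k_0\in\overline{\C_+}$ by a number $\omega(H)$, with $\omega(0)=-\infty$. If $k_0\in\C_+$, it is the order of the pole, counted negatively for a zero. If $k_0\in\R$, consider the disc $|k-k_0-\ii|<1$, which $-1/(k-k_0)$ maps onto a half-plane. For a quotient of bounded holomorphic functions on this disc, let $\omega$ be the mean type \cite[Theorems 9 and 10]{dB}. When $H$ has no pole near $k_0$,
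\[
\omega(H)=\limsup_{\kappa\to0}\kappa\log|H(k_0+\ii\kappa)| .
\]
In both cases $\omega(H_1H_2)=\omega(H_1)+\omega(H_2)$. A holomorphic function which is $O(\kappa^{-N})$ has $\omega\le0$. Moreover, a bound $\omega(H_n)\le\omega_0$ passes to the limit when the $H_n$ are holomorphic and uniformly $O(\kappa^{-N})$. For real $k_0$, the last two facts hold because $\kappa\ge|k-k_0|^2/2$ on the disc, so that the Phragm\'en--Lindel\"of principle applies to $(k-k_0)^{2N}H_n$.

\begin{lemma}\label{lem:wronskian}
If $k_0\in\R$, or if $k_0\in\C_+$ and $h'(k_0)\ne0$, then $\omega(\Psi^U(f,f'))\le0$.
\end{lemma}

\begin{proof}
By \eqref{rankone}, we can factor $\Psi(g,g')=\psi(g)\psi^\dagger(g')$ into meromorphic functions of $k$. For families $\mathbf g,\mathbf g'$ of $r\ge0$ test functions, let
\[
\cW(\mathbf g,\mathbf g')=\det\big[\partial_k^{a}\psi(g_i)\big]\,\det\big[\partial_k^{a}\psi^\dagger(g_i')\big],\qquad 0\le a<r,\quad 1\le i\le r .
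\]
Andr\'eief's identity gives, with a constant $\gamma_r\ne0$,
\[
\det\big[(\Pi_k-\Pi_l)(g_i,g_j')\big]=\gamma_r(l-k)^{r^2}\cW(\mathbf g,\mathbf g')+O\big((l-k)^{r^2+1}\big).
\]
By Laplace's expansion and Theorem \ref{thm:minors}(2), the left side times $\Delta(k)\Delta(l)$ is holomorphic in $(k,l)$ and bounded on bounded sets. So $\Delta^2\cW$ is holomorphic and $O(\kappa^{-r^2})$. Consequently
\[
0\le\omega_*:=\sup_{r,\mathbf g,\mathbf g'}\omega\big(\cW(\mathbf g,\mathbf g')\big)\le-2\omega(\Delta)<\infty .
\]

Let $\cW_n$ be obtained by adjoining $f_n$ to $\mathbf g$ and $f_n'$ to $\mathbf g'$. Choose $g,g'$ with $\Psi_0=\Psi(g,g')\not\equiv0$. The functions $\Delta^2\Psi(\cdot,g')$ and $\Delta^2\Psi(g,\cdot)$ factor $\Delta^4\Psi_0\Psi$, so the product of their Wronskians is $(\Delta^4\Psi_0)^{r+1}\cW_n$. Expand both Wronskians along the new entries. We obtain a sum of terms
\[
\partial_k^a\big(\ee^{\ii Th_n}\alpha_n\big)\,\partial_k^b\big(\ee^{-\ii Th_n}\beta_n\big),\qquad a,b\le r,
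\]
whose coefficients are holomorphic, independent of $n$, and $O(\kappa^{-N})$. By Lemma \ref{lem:product}, $T^{-2r}(\Delta^4\Psi_0)^{r+1}\cW_n$ is uniformly $O(\kappa^{-N})$ for some $N$. The only term which survives in the limit has $a=b=r$, with all derivatives falling on the exponentials. Thus
\[
T^{-2r}\cW_n\longrightarrow(h')^{2r}\,\cW(\mathbf g,\mathbf g')\,\Psi^U(f,f').
\]
Our hypothesis gives $\omega(h')=0$. Since $\omega(\cW_n)\le\omega_*$, we get $\omega(\cW(\mathbf g,\mathbf g'))+\omega(\Psi^U(f,f'))\le\omega_*$. Now take the supremum over $\mathbf g,\mathbf g'$.
\end{proof}

A related use of a derivation to exclude recurrence appears in Shkarin's work on the Volterra operator \cite{Shk}.

\subsection{Real intervals without stationary points}\label{sec:real}
Let $H\not\equiv0$ be such that $\Delta^NH$ is holomorphic, and bounded on bounded sets, for some $N$. Let $\nu(H)$ be the singular part of the limit of the measures $\log|H(\lambda+\ii\kappa)|\dd\lambda$ as $\kappa\to0$. Canonical factorization in half-discs gives the following standard facts.
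\begin{itemize}
\item $\nu(H_1H_2)=\nu(H_1)+\nu(H_2)$, and $\nu(H_1+H_2)\le\max(\nu(H_1),\nu(H_2))$.
\item An upper bound on $\nu(H_n)$ by a singular measure passes to the limit on the diameter of a half-disc in which the $H_n$ are holomorphic and uniformly bounded.
\item If $H$ is holomorphic in a half-disc, with bounded boundary values and $\nu(H)\le0$ on the diameter, then $H$ is bounded in smaller half-discs.
\end{itemize}

Let now $f,f'$ lie on one line, and let $\sP^U_k$ be the family which Proposition \ref{prop:static} attaches to $U$ on this line. Put
\[
F(k)=\la\sP_k^Uf',f\ra,\qquad F_n(k)=\Pi_k(f_n,f_n').
\]
Then $F'=-\Psi^U(f,f')/2\pi$. The functions $\Delta F_n$ are uniformly bounded by \eqref{growth}. Along a subsequence, $F_n$ converges to $F_\infty=F+\text{const}$.

\begin{lemma}\label{lem:real}
Every $\lambda_0\in\R$ with $h'(\lambda_0)\ne0$ has a neighbourhood, independent of $f,f'$, on which $\nu(F)\le0$ and $|F(\lambda)-F(\lambda')|\le1$ almost everywhere.
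\end{lemma}

\begin{proof}
We assume $h'(\lambda_0)>0$. In the other case, exchange the roles of the two arguments of $\Pi$.

{\bf First step. The off-diagonal entries.} Choose a small triangle in $\C_+$ whose base is an interval $I$ around $\lambda_0$, with base angles $\pi/4$. The function $\Delta$ has countably many zeros, and nonzero nontangential limits almost everywhere. So we can arrange that $|\Delta|$ is bounded below on the two slanted sides. For large $n$, $\im h_n$ is comparable to $\kappa$ in the triangle, and it increases along both sides toward the apex.

Fix $g,g'$, let $\gamma_n$ be the value of $\Pi(f_n,g')$ at the apex, and set
\[
a_n=\ee^{-\ii Th_n}\big(\Pi(f_n,g')-\gamma_n\big),\qquad b_n=\ee^{\ii Th_n}\,\Pi(g,f_n').
\]
For $\kappa\le1/T$, the functions $\Delta\Pi(f_n,g')$, $\Delta\Pi(g,f_n')$ and $\ee^{\pm\ii Th_n}$ are bounded, by \eqref{growth}. Integrate \eqref{alphabeta} along the sides, downward from the apex for $a_n$, and upward from height $1/T$ for $b_n$. This shows that $\gamma_n=O(T^2)$, and that $a_n$ and $b_n$ are $O(T^2)$ on the sides. By the maximum principle,
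\begin{equation}\label{T2}
|\Delta a_n|+|\Delta b_n|\le CT^2\quad\text{in the triangle.}
\end{equation}
Extend $\chi\in C_c^\infty(I)$ to a function on the triangle which vanishes near the slanted sides and satisfies $\bar\partial\chi=O(\kappa^2)$. Stokes' formula and \eqref{T2} give
\begin{equation}\label{weak}
\int\chi(\lambda)\Delta(\lambda)\big(\Pi_\lambda(f_n,g')-\gamma_n\big)\dd\lambda=O\Big(T^2\int_0^\infty\kappa^2\ee^{-T\kappa/C}\dd\kappa\Big)\longrightarrow0 .
\end{equation}
Taking $\chi$ with $\int\chi\Delta\ne0$, we see that $\gamma_n$ is bounded.

{\bf Second step. Their product.} Put $E_n=\Delta^2a_nb_n$. It is $O(1)$ on $I$ and $O(T^4)$ in the triangle. On compact subsets of the open triangle which avoid the zeros of $\Delta$, iterate four times the equation
\[
\ii Th_n'a_n+a_n'=-\frac{\alpha_n}{2\pi\Delta^2}.
\]
With \eqref{T2}, this gives $a_n=\sum_{a=0}^3O(T^{-1-a})\alpha_n^{(a)}+O(T^{-2})$. The same holds for $b_n$ and $\beta_n$. By Lemma \ref{lem:product}, $E_n=O(T^{-2})$ on these compact sets.

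Take a half-disc centred at $\lambda_0$, inside the triangle, whose arc avoids the zeros of $\Delta$. Let $B_+$ be the concentric half-disc of half the radius. For $k\in B_+$, the Poisson kernel at a point $l$ of the arc is comparable to $\im k\,\im l$. So, for a small fixed $\delta$, the part $\im l<\delta$ of the arc has less than half the harmonic measure of the rest of the arc. The loss $T^4$ on the first part is then absorbed by the gain $T^{-2}$ on the second. Therefore
\begin{equation}\label{En}
E_n\text{ is uniformly bounded in }B_+,\qquad E_n\to0\text{ in }B_+ .
\end{equation}

{\bf Third step. The singular part.} Let $\nu_*$ be the least upper bound of the measures $\nu(\det M)$, over all matrices $M=[\Pi(g_i,g_j')]$ of all sizes $r\ge0$ with $\det M\not\equiv0$. By Theorem \ref{thm:minors}(2), $0\le\nu_*\le-\nu(\Delta)$. Given $M$, consider
\[
D_n=\det\begin{pmatrix}M&\big(\Pi(g_i,f_n')\big)_i\\ \big(\Pi(f_n,g_j')-\gamma_{n,j}\big)_j&F_n\end{pmatrix},
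\]
where $\gamma_{n,j}$ is the constant attached to $g_j'$ in the first step. This is a linear combination of minors of $\Pi$ with constant coefficients, so $\nu(D_n)\le\nu_*$. By \eqref{En}, $\Delta^{r+1}D_n$ is uniformly bounded in $B_+$, and it converges to $\Delta^{r+1}F_\infty\det M$. Hence $\nu(\det M)+\nu(F_\infty)\le\nu_*$ on the diameter of $B_+$, unless $F_\infty=0$. Taking the supremum over $M$ gives $\nu(F_\infty)\le0$. So $\nu(F)\le0$.

{\bf Fourth step. The boundary values.} Let $\mathcal H$ be the separable Hilbert space generated by the $f_n$ and $f_n'$. After extraction, $f_n\rightharpoonup f_\infty$ in $\mathcal H$. Apply Theorem \ref{thm:minors}(2) to a countable dense set. For almost all $\lambda$, the form $\Pi_\lambda$ is then bounded on $\mathcal H$. For almost all $(\lambda,\lambda')$, the product of the first $r$ singular values of $Z=\Pi_\lambda-\Pi_{\lambda'}$ is bounded independently of $r$. So $Z$ has essential norm at most $1$.

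By \eqref{weak} and dominated convergence, $\Pi_\lambda(f_\infty,f_m')$ is constant in $\lambda\in I$, for every $m$. Therefore $Z(f_n,f_n')=Z(f_n-f_\infty,f_n')$ for almost all $\lambda,\lambda'\in I$. The vectors $f_n-f_\infty$ tend weakly to zero and have norm at most $1+o(1)$. It follows that
\[
\limsup_{n\to\infty}|F_n(\lambda)-F_n(\lambda')|\le1 .
\]
The functions $\Delta(\lambda)\Delta(\lambda')(F_n(\lambda)-F_n(\lambda'))$ are uniformly bounded, and they converge weakly-$*$ to $\Delta(\lambda)\Delta(\lambda')(F(\lambda)-F(\lambda'))$. Fatou's lemma completes the proof.
\end{proof}

\subsection{Analytic continuation}

\begin{proposition}\label{prop:rational}
The polynomial $h'$ has a root $k_0\in\C_+$ which is a zero of $\Delta$. The function $\Phi^U(p,p',\cdot)$ is rational and equal to $1$ at infinity. Its only possible poles are $k_0$ and $\bar k_0$, and their orders are bounded independently of $p,p'$. Moreover
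\begin{equation}\label{reflection}
\Phi^U(p,p',\bar k)=\overline{\Phi^U(p',p,k)} .
\end{equation}
\end{proposition}

\begin{proof}
Fix a line. By Lemma \ref{lem:real} and Proposition \ref{prop:static}(3), for almost all $\lambda<\lambda'$ near a point where $h'\ne0$, the operator $\sP^U_\lambda-\sP^U_{\lambda'}$ is a projection of norm at most $1$. It is therefore self-adjoint. So $\sP_\lambda^U-(\sP^U_\lambda)^*$ is constant on each component of $\{\lambda\in\R:h'(\lambda)\ne0\}$, and all increments within a component are orthogonal projections.

Take $f'=f$. Then $F$ is essentially bounded on $\R$, and $\im F$ is constant on each component. By Lemma \ref{lem:wronskian}, $F$ has no pole in $\C_+$ except possibly at a root of $h'$. The same lemma, integrated along a vertical segment, shows that $\nu(F)$ has no positive atom. With Lemma \ref{lem:real}, this gives $\nu(F)\le0$ on all of $\R$. So $F$ is bounded near every real point.

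By Schwarz reflection, $F'$ extends across each component, with real values there. Near a real root $\lambda_0$ of $h'$ we have $|F'|\le C/\kappa$. The mean value inequality for $\log|F'|$ improves this to $|F'|\le C/|k-\lambda_0|$. A simple pole of $F'$ would make $F$ unbounded, so the singularity is removable. By polarization and the uniform boundedness principle, $\Psi^U$ and $\Phi^U$ extend meromorphically to $\C$, as forms on $L^2$ of any bounded interval of the line. They satisfy \eqref{reflection}. Their poles in $\C_+$ are common zeros of $h'$ and $\Delta$.

The positive superharmonic function $-\log|\Delta|$ is bounded for $\im k\ge R$. Hence its integrals over the intersections of $\C_+$ with unit discs are uniformly bounded. By \eqref{growth} and the mean value inequality, $\Phi^U_k(f,f')$ grows at most polynomially, so it is rational. Its value at infinity is given by \eqref{logPhi}, and the orders of its poles are bounded by \eqref{growth}. These rational functions lie in a finite-dimensional space. By the continuity in Lemma \ref{lem:jost}(2), the conclusions therefore hold pointwise for $p,p'$ on one line.

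If $h'$ and $\Delta$ had no common zero in $\C_+$, then $\Phi^U$ would equal $1$ on every line. This would give $w[U(t)]=0$ and $U=0$. So $k_0$ exists, and it is unique because $h'$ is real of degree at most two.

For general $p,p'$, let $p_a$ and $p_a'$ be the points with $x=a$ on their respective lines. By \eqref{rankone}, for $\im k\ge R$,
\[
\Phi^U(p,p')=\Phi^U(p,p_a)\,\Phi^U(p_a',p')\,\frac{\Phi^U(p_a,p_a')}{\Phi^U(p_a,p_a)\Phi^U(p_a',p_a')}.
\]
As $a\to\infty$, the translates of $U$ by $(0,a,0)$ tend to zero in $\Omega$, so the fraction tends to $1$. Thus $\Phi^U(p,p')$ is a limit of rational functions with a fixed denominator and value $1$ at infinity. All the assertions pass to the limit.
\end{proof}

\section{The limit is a solitary wave}\label{sec:soliton}

By Proposition \ref{prop:rational}, $h'=12e_t(k-k_0)(k-\bar k_0)$. So $e=e_t(1,c(k_0))$, and it remains to prove that $U$ is invariant under translations along $e$. We encode the pole at $k_0$ by a point of a Grassmannian, as in Wilson's description of rational KP solutions \cite{Wil}. We also need a form of the drift argument for unipotent flows.

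\begin{lemma}\label{lem:drift}
Let $\mathfrak n$ be a commutative algebra of nilpotent operators on a finite-dimensional space, and let $\cV$ be a subspace. Suppose that $S_n\in\mathfrak n$, $|S_n|\to\infty$, $S_n/|S_n|\to S_*$ and $\ee^{S_n}\cV\to\cV_\infty$. Then $\ee^{aS_*}\cV_\infty=\cV_\infty$ for all $a\in\R$.
\end{lemma}

\begin{proof}
The exponential is polynomial on $\mathfrak n$, so the set of triples $(1/|S|,S/|S|,\ee^S\cV)$ is semialgebraic. Its closure contains $(0,S_*,\cV_\infty)$. The curve selection lemma \cite[Theorem 2.5.5]{BCR} gives a semialgebraic curve $S(\rho)$, defined for large $\rho$, with $|S(\rho)|=\rho$, $S(\rho)/\rho\to S_*$ and $\ee^{S(\rho)}\cV\to\cV_\infty$. Its Puiseux expansion shows that $S'(\rho)\to S_*$. Now let $\rho\to\infty$ in
\[
\ee^{S(\rho+a)}\cV=\ee^{S(\rho+a)-S(\rho)}\,\ee^{S(\rho)}\cV .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
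Let $z=k-k_0$. Choose $g_0,g_0'$ with $\Psi(g_0,g_0')\not\equiv0$, and factor $\Psi$ by
\[
\psi(g)=\Psi(g,g_0'),\qquad \psi^\dagger(g')=\Psi(g_0,g')/\Psi(g_0,g_0').
\]
There are $N\ge2$ and a closed disc about $k_0$ on which all the functions $z^N\psi(g)$ and $z^N\psi^\dagger(g')$ are holomorphic. Choose $f_0,f_0'$ with $\Psi^U(f_0,f_0')\not\equiv0$, and shrink the disc so that this function has no zero for $z\ne0$.

The product $\psi(f_{0,n})\psi^\dagger(f_{0,n}')$ converges to $\Psi^U(f_0,f_0')$. By Hurwitz's theorem, after extraction,
\[
z^N\psi(f_{0,n})=P_n\,\ee^{\ii Th_n+\ell_n},\qquad z^N\psi^\dagger(f_{0,n}')=P_n^\dagger\,\ee^{-\ii Th_n+\ell_n^\dagger}.
\]
Here $P_n,P_n^\dagger$ are monic polynomials converging to powers of $z$, the functions $\ell_n,\ell_n^\dagger$ are holomorphic, and $\re(\ell_n+\ell_n^\dagger)$ is bounded. By \eqref{growth}, both $\re\ell_n$ and $\re\ell_n^\dagger$ are at most $\log(CT)$. So $\ell_n=O(\log T)$ on a smaller disc, for a suitable branch. Put $S_n=\ii Th_n+\ell_n$, so that $S_n/T\to\ii h$. For all $f,f'$, the functions
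\[
\ee^{-S_n}\psi(f_n)=\frac{P_n}{z^N}\,\frac{\Psi(f_n,f_{0,n}')}{\Psi(f_{0,n},f_{0,n}')},\qquad \ee^{S_n}\psi^\dagger(f_n')=\frac{z^N}{P_n}\,\Psi(f_{0,n},f_n')
\]
converge on a small circle around $k_0$. Their limits $\psi_\infty(f)$ and $\psi^\dagger_\infty(f')$ have product $\Psi^U(f,f')$.

Let $\mathcal O$ be the ring of holomorphic germs at $k_0$. The finite-dimensional space $z^{-N}\mathcal O/z^N\mathcal O$ carries the pairing $\Res(H_1H_2)$. The algebra $\mathfrak n=z\mathcal O/z^{2N}\mathcal O$ acts on it by multiplication, and $h-h(k_0)$ is nonzero in $\mathfrak n$. Let $\cV$ be the span of all the $\psi(g)$. Every $\psi^\dagger(g')$ annihilates $\cV$, because $\Psi$ is the derivative of a meromorphic function.

After extraction, $\ee^{-S_n}\cV\to\cV_\infty$. Then $\psi_\infty(f)\in\cV_\infty$, and $\psi^\dagger_\infty(f')$ annihilates $\cV_\infty$. Constant factors do not move subspaces, so Lemma \ref{lem:drift} gives $\ee^{-\ii ah}\cV_\infty=\cV_\infty$. Therefore
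\[
\Res_{k_0}\ee^{-\ii ah}\,\Psi^U(p,p',\cdot)=0\qquad\text{for all }a\in\R\text{ and all }p,p' .
\]
For $p=p'+ae$ this says that $\Res_{k_0}\Phi^U(p'+ae,p',\cdot)=0$. By \eqref{reflection}, the residue at $\bar k_0$ vanishes too. Writing $\Phi^U=1+\Phi_1/k+O(k^{-2})$, we obtain
\[
\Phi_1(p'+ae,p')=0 .
\]
The case $a=0$ and \eqref{rankone} show that $\Phi_1(p,p')=\varphi(p)-\varphi(p')$ for a continuous function $\varphi$. So $\varphi$ is invariant under translations along $e$. Finally $\partial_x\Phi^U=w\Phi^U$ and $kw\to\ii U/2$, which gives $U=-2\ii\,\partial_x\varphi$. Hence $U$ has the same invariance.
\end{proof}

\appendix

\section{Jost functions in the energy space}\label{app:jost}

We prove Lemma \ref{lem:jost}, allowing either sign of $\im k$. Split $u=u_\flat+u_\sharp$, where $u_\flat=\one_{|D|\le1}u$. The idea is to write $\mu=\ee^\phi(1+\varrho)$ with $\phi=G_ku_\flat$. In general only the differences of $\phi$ are defined.

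\subsection{The Miura variable}
Let $a=\partial_xG_ku_\flat$. We have $|\xi/\sigma_k|\le1/2\kappa$. The norms $\|\xi/\sigma_k\|_{L^2(|\xi|\le1)}$ and $\|1/\sigma_k\|_{L^3(|\xi|>1)}$ are $O(\kappa^{-1/2})$. Hence
\[
\|a\|_{L^2}+\|a_x\|_{L^2}\le C\kappa^{-1},\qquad \|a\|_{L^\infty}+\|a_x\|_{L^\infty}+\|G_ku_\sharp\|_{L^6}\le C\kappa^{-1/2}.
\]
The equation for $\varrho$ is
\begin{equation}\label{rho}
\varrho=G_kH,\qquad H=(u_\sharp+a^2)(1+\varrho)+2a\varrho_x .
\end{equation}
We solve it in the norm $\|\varrho\|_*=\|\varrho\|_{L^6\cap L^\infty}+\|\varrho_x\|_{L^2\cap L^6}+\|\varrho_{xx}\|_{L^2}$. Only the norms of $u$ in $L^2\cap L^3$ and of $u_x$ in $L^2$ will be used. All these norms are invariant under shears $x\mapsto x-2y\re k$, so we may assume $\re k=0$. With $Y=1+\|\varrho\|_*$, H\"older's inequality gives
\[
\|H\|_{L^2}+\|H_x\|_{L^2}+\|H-u_\sharp\|_{L^{3/2}}\le CY .
\]
For $\zeta=G_kH$, the bound \eqref{HLS} and the equation $\cL_k\zeta=-H$ give
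\[
\kappa\|\zeta_x\|_{L^2}+\kappa\|\zeta_{xx}\|_{L^2}+\kappa^{1/2}\|\zeta\|_{L^6}+\|\zeta_y\|_{L^2}\le CY .
\]
Moreover
\[
\|\zeta_x\|^2_{L^\infty_yL^2_x}\le2\|\zeta_y\|_{L^2}\|\zeta_{xx}\|_{L^2},\qquad \|\zeta\|^4_{L^\infty_yL^4_x}\le4\|\zeta_y\|_{L^2}\|\zeta\|_{L^6}^3 .
\]
The one-dimensional Gagliardo--Nirenberg inequalities now give $\|\zeta\|_*\le C\kappa^{-1/4}Y$. The same estimate holds for the linear part of the map $\varrho\mapsto\zeta$. So for large $\kappa$, equation \eqref{rho} has a unique solution, and $\|\varrho\|_*\le C\kappa^{-1/4}\le1/2$. It is holomorphic in $k$ and norm continuous in $u\in E$. For fixed $k$, the bounds on $\varrho_x$ and $\varrho_y$ show that it is H\"older continuous in $X$, uniformly in $u$.

Put $w=a+\varrho_x/(1+\varrho)$. Then \eqref{rho} gives $\cL_kw+\partial_x(w^2+u)=0$, which is \eqref{Miura}. We have $\|w\|_{L^2}\le C/\kappa$ and $\|w\|_{L^4}\le C\kappa^{-1/4}$. Since $k\partial_xG_k\to\ii/2$ strongly as $k\to\ii\infty$, it follows that $kw\to\ii u/2$. Both $w_x$ and $\partial_x^{-1}w_y=\ii(w_x+2\ii kw+w^2+u)$ are bounded in $L^2$, so $w$ is bounded in $E+\ii E$.

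If $u_n\rightharpoonup u$ in $\cB$, then $a_n\to a$ boundedly and pointwise. Along a subsequence, $\varrho_n$ converges locally uniformly. The limit solves \eqref{rho}, so it equals $\varrho$. This proves weak continuity, and statement (1).

\subsection{The two-point function}
For $u\in\Omega$, define
\[
\phi(p)-\phi(p')=\frac1{4\pi^2}\int_{|\xi|\le1}\frac{\ee^{\ii(x\xi+y\eta)}\hat u(t,\xi,\eta)-\ee^{\ii(x'\xi+y'\eta)}\hat u(t',\xi,\eta)}{\sigma_k}\dd\xi\dd\eta .
\]
Since $u_t=-\partial_x(u_{xx}+3u^2)+3\partial_yv$, the numerator is at most $|p-p'|(|\xi|+|\eta|)$ times a function bounded in $L^2$. Also $|\xi|+|\eta|\le C|k||\sigma_k|$ for $|\xi|\le1$, and $\sigma_k:\R^2\to\C$ is a bijection with Jacobian $2\kappa$. Splitting the integral at $|\sigma_k|=\delta$ gives
\begin{equation}\label{phi}
|\phi(p)-\phi(p')|\le C\kappa^{-1/2}\Big(\delta|k||p-p'|+\log^{1/2}(1+\kappa/\delta)\Big).
\end{equation}
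The part $|\sigma_k|>\delta$ is a pairing with $L^2$ functions, and the other part is uniformly small as $\delta\to0$. So the difference is jointly continuous in $(u,p,p')$.

Write $\phi^\dagger(k)=\overline{\phi(\bar k)}$ and $\varrho^\dagger(k)=\overline{\varrho(\bar k)}$. We define $\phi+\phi^\dagger$ by applying to $u_\flat$ the sum of the two symbols, which is $2\xi^2/\big(\sigma_k(\xi,\eta)\sigma_k(-\xi,-\eta)\big)$. Its norm in $L^2(|\xi|\le1)$ is $O(\kappa^{-3/2})$. Set
\[
\Phi(p,p')=\ee^{\phi(p)-\phi(p')+(\phi+\phi^\dagger)(p')}\,\big(1+\varrho(p)\big)\big(1+\varrho^\dagger(p')\big).
\]
For $t=t'$ this makes sense for any element of $\cB$. Statement (2) follows, with $\delta^{-1}=|k|\la p-p'\ra$ in \eqref{phi}.

If $u\in\partial_xH^\infty$, then $\phi=G_ku_\flat\in H^\infty$. The function $\mu=\ee^\phi(1+\varrho)$ solves $(\cL_k+u)\mu=0$, and $\mu-1\in L^6$. It is unique because $\cL_k$ is injective on $L^4+L^6$, and $G_ku$ is a contraction on that space by \eqref{HLS}. This is (3). \qed

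\section{Density of generic data}

\begin{lemma}\label{lem:generic}
The generic elements of $\cD$ are dense in $E$.
\end{lemma}

\begin{proof}
Let $u\in\cD$, and let $K_k=G_ku$ act on $L^2(B)$ as in Section \ref{sec:static}.

{\bf First step. Large $k$.} By \eqref{gk} and van der Corput's lemma, $|g_k|\le C\min(|y|^{-1/2},|\kappa y|^{-1})$. If $y\re k<-|x|$, the phase has no stationary point, and $|g_k|\le C/|y\re k|$. By Schur's test, the part $y<y'$ of $K_k$ tends to zero in norm as $k\to\infty$ in $\overline{\C_+}$ with $\re k\ge0$. The part $y>y'$ does so when $\re k\le0$. In each case the other part is a Volterra operator with uniformly bounded resolvent.

So $(1-K_k)^{-1}$ is bounded for large $k\in\overline{\C_+}$, uniformly for bounded potentials supported in $B$. Since $K_k$ is bounded in $\fS_3$, $|\det_3(1-K_k)|$ is bounded below there. Thus the entire function $\det_3(1-K_k)$ has finitely many zeros in $\overline{\C_+}$. By \eqref{det3}, $u$ is generic if these zeros are simple and none is real.

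{\bf Second step. Products of eigenfunctions.} Let $k\in\overline{\C_+}$, and let $\varphi=G_k(u\varphi)$ and $\varphi^\dagger=G_k^{T}(u\varphi^\dagger)$ be nonzero, where $G_k^T$ is the transpose. We claim that
\begin{equation}\label{nonreal}
\int\zeta\,\im(\varphi\varphi^\dagger)\ne0\quad\text{for some }\zeta\in\cD .
\end{equation}
Otherwise $\im(\varphi\varphi^\dagger)$ is independent of $x$ and integrable in $x$, so $\varphi\varphi^\dagger$ is real. For $y$ above the support of $u$, both factors have Fourier support in $\xi\le0$. A real-valued function in the Hardy space $H^1$ vanishes, so one of the factors vanishes at this $y$, and hence for all larger $y$.

Say this factor is $\varphi$; the other case is the same. For $\chi$ compactly supported in $y$ and any real $s$,
\[
\|\ee^{sy}\chi\|_{L^\infty_yL^2_x}\le\|\ee^{sy}\cL_k\chi\|_{L^1_yL^2_x}.
\]
To see this, take the Fourier transform in $x$, and integrate each equation in the direction in which it contracts. If $\varphi=0$ for $y\ge y_0$, apply the inequality to $\varphi$ cut off between $y_0-2\delta$ and $y_0-\delta$, where $4\delta\|u\|_{L^\infty}\le1$. Letting $s\to+\infty$ gives $\varphi=0$ for $y\ge y_0-\delta$. By iteration $\varphi=0$, a contradiction.

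{\bf Third step. An extremal potential.} In a given open subset of $E$, choose $u\in\cD$ by three successive conditions on the zeros of $\det_3(1-K_k)$ in $\overline{\C_+}$. First minimize their total multiplicity. Then maximize their number. Finally minimize the sum of the dimensions of the kernels of $1-K_k$.

Let $k_0$ be one of these zeros, and perturb $u$ to $u+s\zeta$, with $\zeta\in\cD$ and $s$ small and real. By Rouch\'e's theorem and extremality, the zero neither leaves $\overline{\C_+}$ nor splits, and the dimension of the kernel is constant. So the zero $k(s)$ and the kernel depend smoothly on $s$. Fix a nonzero solution $\varphi^\dagger$ of the transposed equation at $k_0$. Differentiate the eigenvalue equation at $s=0$ and pair it with $u\varphi^\dagger$. For every $\varphi$ in the kernel, this gives
\[
k'(0)\,b(\varphi)+\int\zeta\varphi\varphi^\dagger=0,\qquad b(\varphi):=\int u\varphi^\dagger\,(\partial_kG_k)(u\varphi).
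\]
By \eqref{nonreal}, the linear form $b$ is injective on the kernel. So the kernel has dimension one and there is no Jordan chain. This means that the zero is simple \cite{GS}.

Normalize $b(\varphi)=1$. If $k_0$ were real, then $\im k(s)\ge0$ would force $k'(0)$ to be real for every $\zeta$, contrary to \eqref{nonreal}. Hence $u$ is generic.
\end{proof}

\end{document}
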